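\documentclass[a4paper,11pt,oneside]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ndim}{\operatorname{dim}_{\text{\rm N}}}

\begin{document}

\title{The Nagata dimension of injective metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that every metric space of combinatorial dimension $n$, in the sense of Dress, has Nagata dimension at most $n+1$, with a constant depending only on $n$. In particular, the Nagata dimension of an injective metric space exceeds its topological dimension by at most one. No local compactness, bounded geometry or symmetry is assumed. The same argument shows that every group acting properly and coboundedly on an injective space has finite Nagata dimension. This covers all Helly groups, hence all Garside groups and Artin groups of type FC.
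\end{abstract}

\bigskip
In~\cite{JL1}, J{\o}rgensen and Lang bound the (Assouad--)Nagata dimension of planar geodesic spaces by two and that of Hadamard $3$-manifolds by three, and they deduce that these manifolds are absolute Lipschitz retracts. Behind this lies a general question: which forms of nonpositive curvature force the Nagata dimension to be bounded in terms of the topological dimension? Convexity of the metric does not suffice, as there are two-dimensional CAT(0) complexes of infinite asymptotic dimension (see~\cite{K} and the introduction of~\cite{BCGO}). The bounds known in all dimensions use further structure, such as curvature pinching, homogeneity or apartments~\cite{LS}. For the weaker asymptotic dimension there are also bounds based on hyperplanes~\cite{W} or hierarchies~\cite{BHS}.

Here we answer the question for {\em injective} metric spaces, that is, for absolute $1$-Lipschitz retracts. An injective space of dimension $n$ has Nagata dimension $n$ or $n+1$. More generally, the upper bound holds, with a uniform constant, for every metric space satisfying the $2(n+1)$-point inequality of Dress~\cite{Dre} (see Theorem~\ref{thm:main}). For $n=1$ this inequality characterizes subsets of trees. We do not know whether the value $n+1$ occurs. The proof tolerates additive errors, and it shows that every group with a proper and cobounded action on an injective space has finite Nagata dimension (see Theorem~\ref{thm:groups}). This applies to hierarchically hyperbolic groups~\cite{HHP}, where the case of mapping class groups is due to Hume~\cite{Hu}, and to all Helly groups~\cite{CCGHO}. The latter include Garside groups of finite type and Artin groups of type FC~\cite{HO}, as well as finitely presented graphical $C(4)$--$T(4)$ groups, so the $C(4)$--$T(4)$ part of Question~5.3 in~\cite{BCGO} has a positive answer. We also obtain a Lipschitz extension theorem (see Theorem~\ref{thm:ext}).

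The proof has two parts. We first cover the space by a fixed number of sets, each of which can be strongly contracted by a map of controlled displacement (Proposition~\ref{pro:compress}). The plan of deriving a contraction from a colouring without long monochromatic geodesics comes from Wright's work on cube complexes~\cite{W}. In the absence of hyperplanes, we produce the colouring by combining Dress's inequality with a labelling argument of Erd\H{o}s--Szekeres type~\cite{ES}, and we add up the scales as in Assouad's embedding theorem~\cite{A}. The contractions improve the constant of a given cover but increase the number of colours. In the second part we remove the extra colours by Lipschitz obstruction theory, along the lines of~\cite{Dra, FW, CDMW}. This costs less than was gained, so the optimal constant is bounded (Proposition~\ref{pro:main}).

\medskip
Let us fix the terminology. Let $(X,d)$ be a metric space. An {\em $r$-chain} is a finite sequence in which consecutive points are at distance at most $r$. Given a colouring of $X$, an {\em $r$-component} is a maximal set of points any two of which are joined by a monochromatic $r$-chain. A {\em $(t,\Gamma)$-colouring at scale $r$} uses at most $t$ colours and has $r$-components of diameter at most $\Gamma r$. Scales are always positive. The {\em Nagata dimension} $\Ndim(X)$ is the least $n$ such that, for some $\Gamma$, there are $(n+1,\Gamma)$-colourings at all scales (compare Proposition~1 in~\cite{JL1}). By Tychonoff's theorem, $X$ has a $(t,\Gamma)$-colouring at scale $r$ as soon as all its finite subsets do.

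Write $(y\,|\,z)_x := \frac12(d(x,y)+d(x,z)-d(y,z))$. This quantity is nonnegative and $1$-Lipschitz in $x$. Following~\cite{JL2}, we call $X$ {\em $(n,\delta)$-hyperbolic} if for all points $x_i$, indexed by $i \in \{\pm1,\ldots,\pm(n+1)\}$, there is a permutation $\alpha \ne -\mathrm{id}$ with
\begin{equation}\label{eq:dress}
\sum_i (x_i\,|\,x_{\alpha(i)})_x \le \sum_i (x_i\,|\,x_{-i})_x + \delta.
\end{equation}
The base point $x$ cancels from this inequality.

The space $X$ is {\em injective} if every $1$-Lipschitz map from a subset of a metric space into $X$ has a $1$-Lipschitz extension to the whole space. Injective spaces are geodesic. Every metric space $S$ lies in an injective space $E(S)$, its {\em injective hull}, such that every isometric embedding of $S$ into an injective space extends isometrically to $E(S)$. For finite $S$, the hull is a finite union of convex polytopes in $\ell_\infty(S)$. The {\em combinatorial dimension} of $X$ is the supremum of $\dim E(S)$ over all finite $S \subset X$. We use the following facts.
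\begin{enumerate}
\item[(I)] $X$ has combinatorial dimension at most $n$ if and only if it is $(n,0)$-hyperbolic (Theorem~9 in~\cite{Dre}). In this case $E(X)$ is $(n,0)$-hyperbolic as well~\cite{JL2}.
\item[(II)] If $X$ is injective and, for some $r$, contains no isometric copy of $[-r,r]^{n+1} \subset \ell_\infty^{n+1}$, then $X$ is $(n,\delta)$-hyperbolic for some $\delta$ (Theorem~1.2 in~\cite{JL2}).
\item[(III)] If $X$ is injective, one can assign to every function $g \colon X \to \R$ satisfying $g(z)+g(z') \ge d(z,z')$ a point $\Pi(g) \in X$, such that $d(\Pi(g),z) \le g(z)$ for all $z$ and $d(\Pi(g),\Pi(g')) \le \sup|g-g'|$ (Proposition~3.1 in~\cite{L}).
\end{enumerate}

\begin{lem}\label{lem:approx}
Let $X$ be injective, and let $Y$ be a set with a pseudometric $\rho$, possibly taking the value $\infty$. Suppose that $f \colon Y \to X$ and $e \colon Y \to [0,\infty)$ satisfy $d(f(y),f(y')) \le e(y)+\rho(y,y')+e(y')$. Then there is a $1$-Lipschitz map $F \colon (Y,\rho) \to X$ with $d(F(y),f(y)) \le e(y)$ for all $y$.

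In particular, if a path in $X$ has length at most $s+\varepsilon$ and endpoints at distance $s>0$, then its closed $\varepsilon$-neighbourhood contains a geodesic of length $s$.
\end{lem}

\begin{proof}
Put $g_y(z) := \inf_{y'}\bigl(\rho(y,y')+e(y')+d(f(y'),z)\bigr)$ and $F(y) := \Pi(g_y)$. For the second assertion, let $f$ be the path, parametrized with constant speed on $Y = [0,s]$, and let $e$ be $0$ at the endpoints and $\varepsilon$ elsewhere.
\end{proof}

\medskip
We begin the first part with a combinatorial lemma. It selects locally constant values from a family of intervals, with very weak dependence on their range. The proof adapts the deterministic coin tossing of Cole and Vishkin~\cite{CV}.

\begin{lem}\label{lem:select}
Let $q \ge 1$ be an integer and $T := 4q+6$. Let $Z$ be a metric space, and let $u_0,\ldots,u_T \colon Z \to \{0,\ldots,2^{2^q}\}$ satisfy $u_t(x) \le u_{t+1}(y)$ whenever $d(x,y) \le 2$. Then $Z$ has a colouring with $32$ colours such that for every $2$-component $Z'$ there is an integer $v$ with $u_0 \le v \le u_T$ on $Z'$.
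\end{lem}

\begin{proof}
Let $P(H,T,c)$ denote the same statement for functions $u_0,\ldots,u_T$ with values in $\{0,\ldots,H\}$ and with $c$ colours. It suffices to prove $P(q,q,2)$, and to show that $P(H,T,c)$ implies $P(2^H,2T+2,4c)$ for $H \ge 1$.

For the first claim, put $U := u_0+\dots+u_q$. If $d(x,y) \le 2$, then $U(x)-U(y) \le u_q(x)-u_0(y) \le q$. Colour $Z$ by the parity of $\lfloor U/(q+1) \rfloor$. This integer is then constant on every $2$-component, so $U(x)-U(y) \le q$ for any two points of the component. This forces $u_0(x) \le u_q(y)$, and we can take for $v$ the maximum of $u_0$ on the component.

For the second claim, add $1$ to all functions and index them from $-T-1$ to $T+1$. For $t = 0,\ldots,T$, let $I_t(x) := [u_{-t-1}(x),u_{t+1}(x)]$, and let $\nu_t(x) \in \{0,\ldots,H\}$ be the largest $\nu$ such that $I_t(x)$ contains a multiple of $2^\nu$. If $d(x,y) \le 2$, then $I_t(x) \subset I_{t+1}(y)$. Thus $P(H,T,c)$ applies to the functions $\nu_t$. Consider a $2$-component of the resulting colouring, and an integer $\nu$ with $\nu_0 \le \nu \le \nu_T$ on it. For $x$ in this component, $I_T(x)$ contains a multiple $v(x)$ of $2^\nu$ with $|v(x)-u_0(x)| < 2^\nu$. If $y$ is another of its points and $d(x,y) \le 2$, then $u_0(x)$ and $u_0(y)$ lie in $I_0(x)$, which contains no multiple of $2^{\nu+1}$. Hence $|v(x)-v(y)| < 4\cdot 2^\nu$. Refine the colouring by the residue of $v(x)/2^\nu$ modulo~$4$. Then $v$ is constant on the new $2$-components.
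\end{proof}

The next lemma is the only place where~\eqref{eq:dress} is used. The point $F(x)$ serves as a base point that moves more slowly than $x$. Put $k_0 := 32^n$, and let $\|\cdot\|$ be the maximum norm on $\R^{k_0}$.

\begin{lem}\label{lem:geod}
There is an integer $a = a(n) \ge 1$ with the following property. Let $X$ be $(n,1)$-hyperbolic, let $q \ge 1$ be an integer, and suppose that $2R+1 \le 2^{2^q}$. Let $V \subset X$, and let $F \colon V \to X$ satisfy $d(x,F(x)) \le R$ for all $x$ and $d(F(x),F(y)) \le \frac12 d(x,y)$ whenever $d(x,y) \le aq$. Then there is a $1$-Lipschitz map $\lambda \colon X \to [0,1]^{k_0}$ such that every geodesic of length $aq$ in $V$ contains points $x,y$ with $\|\lambda(x)-\lambda(y)\| = 1$.
\end{lem}

\begin{proof}
Put
\[
T := 4q+6, \quad \tau := 2T+1, \quad A := 8n+14, \quad \ell_j := (4A)^{j+1}\tau, \quad a := 42(4A)^{n+1}.
\]
Then $2\ell_n \le aq$. For $Z \subset V$ let $N(Z) := \{y \in V : d(y,Z) < 1\}$. For $z \in X$ and $x \in V$ let
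\[
h_z(x) := d(z,x)-d(z,F(x))+R+1 \in [1,2R+1].
\]
Along a unit speed geodesic $\gamma$, the function $t-d(z,\gamma(t))$ is nondecreasing. We call its total increase the {\em $z$-defect} of $\gamma$. A {\em $j$-pair over $Z$} consists of a point $z \in X$ and a geodesic $\gamma \colon [-\ell_j,\ell_j] \to N(Z)$ with $z$-defect at most $\tau$. Its {\em centre} is $\gamma(0)$, and its {\em height} is $\lfloor h_z(\gamma(0)) \rfloor$.

We construct successively finer colourings $\chi_0,\ldots,\chi_n$ of $V$, where $\chi_j$ has $32^j$ colours. Let $\cP_j$ be the set of $2$-components of $\chi_j$. Suppose that $\chi_j$ is given, $j<n$, and $Z \in \cP_j$. For $x \in Z$ and $t = 0,\ldots,T$, let $u_t(x)$ be the largest height of a $j$-pair over $Z$ with centre at distance at most $2t+1$ from $x$, or $0$ if there is none. Refining $\chi_j$ on each $Z$ by the colouring from Lemma~\ref{lem:select}, we get $\chi_{j+1}$. For every $Z' \in \cP_{j+1}$ contained in $Z$ there is then an integer $v(Z')$ such that:
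\begin{enumerate}
\item[(a)] every $j$-pair over $Z$ with centre in $N(Z')$ has height at most $v(Z')$;
\item[(b)] if $v(Z') \ge 1$, then every point of $Z'$ is within distance $\tau$ of the centre of a $j$-pair over $Z$ of height at least $v(Z')$.
\end{enumerate}

We claim that for $Z_n \in \cP_n$ there is no geodesic $\gamma_n \colon [-\ell_n,\ell_n] \to N(Z_n)$. Suppose that there is one. Let $Z_j \in \cP_j$ be the set containing $Z_n$, put $z_n := \gamma_n(-\ell_n)$, and choose $x \in Z_n$ with $d(x,\gamma_n(0)) < 1$. For $j<n$, the point $z_n$ and the middle part of $\gamma_n$ form a $j$-pair over $Z_j$, so $v(Z_{j+1}) \ge 1$ by~(a). By~(b) there is a $j$-pair $(z_j,\gamma_j)$ over $Z_j$ of height at least $v(Z_{j+1})$ with centre within distance $\tau$ of $x$. For $j = 0,\ldots,n$, put $c_j := \gamma_j(0)$ and $w_j := \gamma_j(\ell_j)$. The bound on the defect gives
\begin{equation}\label{eq:opp}
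(z_j\,|\,w_j)_x \le 2\tau, \qquad (z_j\,|\,z_j)_x = d(z_j,x) \ge \ell_j-2\tau > (4n+5)\tau.
\end{equation}

Let $j<i$, and let $\xi \colon [0,\ell_i] \to N(Z_i)$ be either of the geodesics $t \mapsto \gamma_i(\pm t)$. We show that its $z_j$-defect exceeds $A\tau$. If not, then one of the first $A$ consecutive subsegments of $\xi$ of length $2\ell_j$ has $z_j$-defect at most $\tau$. With $z_j$ it forms a $j$-pair over $Z_j$, whose centre $\xi(t)$ lies in $N(Z_{j+1})$ and satisfies $t \ge \ell_j$. Since $d(c_i,c_j) \le 2\tau$, the hypothesis on $F$ gives
\[
h_{z_j}(\xi(t)) \ge h_{z_j}(c_i)+(t-A\tau)-\tfrac{t}{2} \ge h_{z_j}(c_j)-3\tau+\tfrac{\ell_j}{2}-A\tau \ge h_{z_j}(c_j)+1.
\]
This contradicts~(a). Hence
\[
d(z_j,\gamma_i(\pm\ell_i)) < d(z_j,c_i)+\ell_i-A\tau.
\]
We also have $d(\gamma_i(-\ell_i),z_i) \le d(c_i,z_i)-\ell_i+\tau$. It follows that both $(z_j\,|\,w_i)_{c_i}$ and $(z_j\,|\,z_i)_{c_i}$ are at least $\frac12(A-1)\tau$. Moving the base point to $x$, we get
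\begin{equation}\label{eq:acute}
(z_j\,|\,w_i)_x,\ (z_j\,|\,z_i)_x \ge \tfrac12(A-3)\tau > (4n+5)\tau \qquad (j<i).
\end{equation}

Now apply~\eqref{eq:dress} to the $n+1$ pairs $(z_j,w_j)$. By~\eqref{eq:opp}, the right side is at most $4(n+1)\tau+1 \le (4n+5)\tau$. Let $j$ be the least index such that $\alpha$ does not interchange the labels $z_j$ and $w_j$. The image and the preimage of the label $z_j$ under $\alpha$ have index at least $j$, and they are not both equal to $w_j$. Thus one of them is $z_j$ or has index greater than $j$. By~\eqref{eq:opp} and~\eqref{eq:acute}, the corresponding term on the left side exceeds $(4n+5)\tau$. This contradiction proves the claim.

Define the coordinates of $\lambda$ as $\min\{1,d(\cdot\,,C)\}$, where $C$ runs through the colour classes of $\chi_n$ and $d(\cdot\,,\emptyset) := \infty$. A geodesic of length $aq$ in $V$ starts in some class $C$, where the corresponding coordinate vanishes. The sets $N(Z)$ with $Z \in \cP_n$ and $Z \subset C$ are disjoint and open in $V$. By the claim, the geodesic leaves their union, and there the coordinate equals~$1$.
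\end{proof}

Put $m := 2^{k_0}$. We say that $X$ is {\em $(K,L)$-compressible at scale $r$} if there are sets $V_1,\ldots,V_m \subset X$ and maps $F_i \colon V_i \to X$ such that every closed $r$-ball lies in some $V_i$, every $F_i$ moves points by at most $Lr$, and
\[
d(F_i(x),F_i(y)) \le K^{-1}d(x,y) \quad\text{for all $x,y \in V_i$ with $d(x,y) \le r$.}
\]
Lemma~\ref{lem:geod} turns such maps into functions $\lambda$, and these will produce new maps of the same kind. The first step takes a double logarithm of $L$ and the second only exponentiates a polynomial, so $L$ can be decreased until it is bounded in terms of $n$.

\begin{pro}\label{pro:compress}
There is a constant $\Lambda = \Lambda(n) \ge 2$ such that every bounded, injective, $(n,\delta)$-hyperbolic space $X$ is $(2^p,\Lambda^p)$-compressible at all scales $r \ge \delta$, for all integers $p \ge 1$.
\end{pro}

\begin{proof}
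We may assume that $\delta>0$. For an integer $q \ge 1$ put
\[
Q := aq, \quad B := 13Q, \quad \beta := B^{2m}, \quad \Lambda_q := \beta^{2\beta}.
\]
As $\log\Lambda_{q+1}$ is bounded by a polynomial in $q$, there is a $q_0 = q_0(n)$ such that $2\beta Q\Lambda_{q+1}+1 \le 2^{2^q}$ for all $q \ge q_0$. We show for $q \ge q_0$ that if $X$ is $(2,\Lambda_{q+1})$-compressible at all scales $r \ge \delta$, then it is $(2^p,\Lambda_q^p)$-compressible at all these scales, for all $p$. Constant maps show that the hypothesis holds when $\Lambda_{q+1}\delta \ge \diam(X)$. The result then follows by descending induction, with $\Lambda := \Lambda_{q_0}$.

Fix $r \ge \delta$ and $p$. Put $s_j := B^{2j+1}r$, $\sigma_i := s_{im} = \beta^i\sigma_0$, and $I := \beta p$. For $i = 0,\ldots,I-1$, take the $m$ sets provided by the hypothesis at scale $\sigma_{i+1}$, and label them $V_j$ with $im < j \le (i+1)m$. Lemma~\ref{lem:geod} applies to $V_j$ in the metric $(Q/s_j)\,d$, with $R = \beta Q\Lambda_{q+1}$. It gives a $(Q/s_j)$-Lipschitz map $\lambda_j \colon X \to [0,1]^{k_0}$ whose image on every geodesic of length $s_j$ in $V_j$ has diameter~$1$. The sum
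\[
\lambda := \sum_{j=1}^{Im} B^j\lambda_j
\]
is $(10r)^{-1}$-Lipschitz. Suppose that $d(x,y) \le 2s_j$ and $\|\lambda_j(x)-\lambda_j(y)\| \ge \frac12$. Estimating the earlier terms by their range and the later terms by their Lipschitz constants, we get
\begin{equation}\label{eq:sum}
\|\lambda(x)-\lambda(y)\| \ge B^j\Bigl(\frac12-\frac{1+2Q}{B-1}\Bigr) \ge \frac{B^j}{4} > 1.
\end{equation}

Call a rectifiable path {\em level} if its image under $\lambda$ has diameter at most~$1$. We claim, for $i = 0,\ldots,I$, that a level path with endpoints at distance at least $\sigma_i$ has length at least $(\beta+1)^i\sigma_0$. This is clear for $i=0$. Suppose that it holds for some $i<I$ and fails for $i+1$. Then there is a level path of length less than $(\beta+1)^{i+1}\sigma_0$ with endpoints at distance exactly $\sigma_{i+1}$. Starting from its initial point, cut it each time the distance from the previous cut point first reaches $\sigma_i$. This yields at most $\beta$ full pieces and a remainder. The broken geodesic through the cut points and endpoints therefore has length at most $(\beta+1)\sigma_i = \sigma_{i+1}+\sigma_i$. By Lemma~\ref{lem:approx}, there is a geodesic of length $\sigma_{i+1}$ within distance $2\sigma_i$ of the path. It lies in some $V_j$ with $im<j\le(i+1)m$, so it contains two points at distance at most $s_j$ whose images under $\lambda_j$ are at distance~$1$. Since $\sigma_i \le s_j/B^2$, the path contains points $x,y$ with $d(x,y) \le 2s_j$ and $\|\lambda_j(x)-\lambda_j(y)\| \ge 1-4Q/B^2 \ge \frac12$. By~\eqref{eq:sum} the path is not level, which proves the claim.

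Note that $(\beta+1)^I\sigma_0 \ge 2^p\sigma_I$. Cutting a level path of length $\ell$ from $x$ to $y$ in the same way, with $\sigma_I$ in place of $\sigma_i$, we obtain
\begin{equation}\label{eq:level}
d(x,y) \le 2^{-p}\ell+\sigma_I.
\end{equation}
For each of the $m$ vectors $e \in \{0,\frac12\}^{k_0}$, let $U_e$ be the set where no coordinate of $\lambda-e$ is an integer. Every closed $2r$-ball lies in some $U_e$, and all rectifiable paths in $U_e$ are level. Let $\rho$ be $2^{-p}$ times the inner metric of $U_e$. By~\eqref{eq:level} and Lemma~\ref{lem:approx}, there is a $1$-Lipschitz map $(U_e,\rho) \to X$ that moves points by at most $\sigma_I = B\beta^{\beta p}r \le \Lambda_q^pr$. Restrict it to the set of points whose closed $r$-ball lies in $U_e$. These sets and maps have the required properties.
\end{proof}

\medskip
We come to the second part. Simplicial complexes carry the $\ell_1$-distance in barycentric coordinates, and $S^k \subset \R^{k+1}$ carries the Euclidean distance. If the supports of two points $y,y'$ of a complex overlap, then the normalization of $\min\{y,y'\}$ lies in both of their simplices, within distance $d(y,y')$ of each. Hence a map that is $L$-Lipschitz on all simplices is $2L$-Lipschitz on such pairs. If it takes values in $S^k$ and $L \ge 1$, it is $2L$-Lipschitz on the whole complex. We write $\cH^k$ for the Hausdorff measure. The following lemma is a variant of the arguments in~\cite{FW, CDMW}.

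\begin{lem}\label{lem:sphere}
Let $k \ge 1$, and suppose that $\pi_i(S^k)$ is finite for $k<i<M$. Let $K$ be a finite simplicial complex of dimension at most $M$, and let $u \colon K \to S^k$ be a Lipschitz map with $\cH^k(u(K)) = 0$ that is $1$-Lipschitz on each simplex of a subcomplex $K_0$. Then $u|_{K_0}$ extends to a map $K \to S^k$ whose Lipschitz constant is bounded in terms of $k$ and $M$.
\end{lem}

\begin{proof}
For a Lipschitz map $v$ from an oriented $k$-cell to $S^k$, let $\vol(v)$ be the integral of the pull-back of the volume form of total mass one. We first show that for $1 \le i \le M$ and $L \ge 1$ there is an $L' \ge L$ with the following property.
\begin{enumerate}
\item[($*$)] Let $v \colon \Delta^i \to S^k$ be a Lipschitz map that is $L$-Lipschitz on $\partial\Delta^i$, with $|\vol(v)| \le k+1$ if $i=k$. Then $v|_{\partial\Delta^i}$ has an $L'$-Lipschitz extension to $\Delta^i$, which for $i<M$ is homotopic to $v$ relative to the boundary.
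\end{enumerate}
Otherwise there are such maps $v_1,v_2,\ldots$ for which the required constants tend to infinity. By the Arzel\`a--Ascoli theorem, we may assume that their boundary values are within distance $1$ of those of $v_1$. Attach to $v_l$, as a collar, the normalized linear homotopy from its boundary values to those of $v_1$. The collars are uniformly Lipschitz, so the resulting maps have the same boundary values and, if $i=k$, bounded volume. For $i<M$ they thus fall into finitely many homotopy classes relative to the boundary. Fix a Lipschitz representative of each class, or simply take $v_1$ if $i=M$. Attaching the reversed collars gives uniformly Lipschitz maps as in~($*$), a contradiction.

We now construct the extension $g$ skeleton by skeleton, together with a Lipschitz homotopy $H$ from $u$ to $g$ on the $(M-1)$-skeleton. On $K_0$ and on all vertices, let $g=u$ and let $H$ be stationary. Let $\sigma$ be an $i$-simplex not in $K_0$, where $i \ge 1$. Then $u$ and $H$ define a Lipschitz map $v$ on the cell $(\sigma\times\{0\}) \cup (\partial\sigma\times[0,1])$, with boundary values $g|_{\partial\sigma}$. Identify this cell with $\sigma$ and choose $g|_\sigma$ by~($*$). If $i<M$, then $H$ has a continuous, hence also a Lipschitz, extension to $\sigma\times[0,1]$. If $i=k-1$, we alter this extension by an element of $\pi_k(S^k)$ so that $|\vol(H|_{\sigma\times[0,1]})| \le 1$. Stationary homotopies have volume zero, and so does $u$ on every $k$-simplex, by the area formula. Therefore $|\vol(v)| \le k+1$ in the step $i=k$, as~($*$) requires.
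\end{proof}

In the next two statements, $X$ is a compact injective space, $\delta \ge 0$, and $N \ge 0$ and $c \ge 1$ are integers. We assume that there is a $c$-Lipschitz map $\varphi \colon X \to X$ with
\begin{equation}\label{eq:phi}
d(x,\varphi(x)) \le c\delta \quad\text{for all $x \in X$}, \qquad \cH^{N+1}(\varphi(X)) = 0.
\end{equation}
It will be important that the following lemma removes a fixed proportion of the colours at once.

\begin{lem}\label{lem:fewer}
Let $k>N$, and suppose that $\pi_i(S^k)$ is finite for $k<i<M$. There is a constant $C = C(k,M,c) \ge 3$ with the following property. Suppose that $X$ has $(M+1,\Gamma)$-colourings at all scales $\ge \delta$, where $\Gamma \ge 1$. Let $r \ge \delta$ be a scale and $s := C\Gamma r$. If $X$ has a colouring with $t$ colours and $s$-components of diameter at most $D$, then it has one with $t-\lfloor t/(k+2) \rfloor$ colours and $r$-components of diameter at most $D+s$.
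\end{lem}

\begin{proof}
Form $\lfloor t/(k+2) \rfloor$ disjoint groups of $k+2$ colour classes. It suffices to recolour the union $Y$ of one such group $Y_0,\ldots,Y_{k+1}$ with $k+1$ colours. Identify $\R^{k+1}$ with the hyperplane of vectors in $\R^{k+2}$ with coordinate sum zero. Let $f \colon X \to \R^{k+1}$ be the orthogonal projection of the map with coordinates $2\min\{1,3d(\cdot\,,Y_i)/s\}$. Put $\kappa := 1/(k+2)$. Then $|f| \le 1/\kappa$, and $f$ is $6/(\kappa s)$-Lipschitz. We first find a map $g \colon X \to S^k$ such that
\begin{equation}\label{eq:g}
|g(x)-g(y)| < \frac{\kappa^2}{2} \ \text{ if } d(x,y) \le r, \qquad \Bigl|g(x)-\frac{f(x)}{|f(x)|}\Bigr| \le \frac{\kappa}{2} \ \text{ if } |f(x)| \ge 1.
\end{equation}

Let $r' := C_1r$, where $C_1 = C_1(k,M) \ge 1$ is chosen below, and take an $(M+1,\Gamma)$-colouring at scale $r'$. It has finitely many $r'$-components $W$. At each point, at most $M+1$ of the functions $\max\{0,1-2d(\cdot\,,W)/r'\}$ are positive, and their sum is at least~$1$. Normalizing them, we get an $8(M+1)/r'$-Lipschitz map $b$ from $X$ to the nerve $K$ of the open $\frac{r'}{2}$-neighbourhoods of the sets $W$, and $\dim K \le M$. Send each vertex $W$ to a point of $W$, and extend over the skeleta using injectivity. This gives a map $\psi \colon K \to X$ that is $C_2\Gamma r'$-Lipschitz on simplices and satisfies $d(\psi(b(x)),x) \le C_2\Gamma r'$, where $C_2 = C_2(M)$.

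Put $h := f\circ\varphi\circ\psi$ and $\eta := \kappa/8$. If $C$ is large in terms of $C_1,C_2,k,c$, then $h$ is $\eta$-Lipschitz on simplices and $|h\circ b-f| \le \eta$. By~\eqref{eq:phi}, the compact set $h(K)$ is $\cH^k$-null. Choose $o \notin h(K)$ with $|o| \le \eta$. Then $u := (h-o)/|h-o|$ is Lipschitz, with no control on the constant, and $\cH^k(u(K))=0$. Let $K_0$ consist of the simplices on which $|h-o| \ge \frac12$. On each of them $u$ is $2\eta$-Lipschitz. If $|f(x)| \ge 1$, then $b(x) \in K_0$, and $u(b(x))$ is within distance $4\eta$ of $f(x)/|f(x)|$. Let $g$ be the composition of $b$ with the extension of $u|_{K_0}$ from Lemma~\ref{lem:sphere}. It satisfies~\eqref{eq:g} if $C_1$ is large enough.

Now let $x \in Y$, and let $\mu$ be the smallest of the coordinates $g_0(x),\ldots,g_{k+1}(x)$. As $g(x)$ is a unit vector with sum zero, some coordinate is at least $\mu+\kappa$. Moreover, $g_i(x) \ge \mu+\kappa$ whenever $d(x,Y_i) \ge \frac{s}{3}$. Indeed, if $x \in Y_j$, then $f_i(x)-f_j(x) = 2$, so $|f(x)| \ge 1$ and $g_i(x)-g_j(x) \ge 2\kappa-\kappa$ by~\eqref{eq:g}. The interval $[\mu,\mu+\kappa]$ contains an open interval of length $\kappa^2$ that is free of coordinates of $g(x)$. Let $J(x)$ be the set of indices of the coordinates below it. Then $1 \le |J(x)| \le k+1$, and $d(x,Y_i) < \frac{s}{3}$ for all $i \in J(x)$.

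Give $x$ the colour $|J(x)|$. If $d(x,y) \le r$, then by~\eqref{eq:g} one of the sets $J(x),J(y)$ contains the other. Thus $J$ is constant along a monochromatic $r$-chain. For $i \in J$, moving each point of the chain by less than $\frac{s}{3}$ produces an $s$-chain in $Y_i$. Hence the original chain has diameter at most $D+s$.
\end{proof}

We can now combine the two parts.

\begin{pro}\label{pro:main}
Let $X$ be a compact, injective, $(n,\delta)$-hyperbolic space with a $c$-Lipschitz map $\varphi$ as in~\eqref{eq:phi}. If $\delta>0$, suppose that $X$ has a $(c,c)$-colouring at scale $\delta$. If $\delta=0$, suppose that $\Ndim(X) \le N$. Then $X$ has $(N+2,\Gamma)$-colourings at all scales $r \ge \delta$, where $\Gamma$ depends only on $n$, $N$ and $c$.
\end{pro}

\begin{proof}
Let $\Gamma(t)$ be $1$ plus the infimum of all $\Gamma$ such that $X$ has $(t,\Gamma)$-colourings at all scales $\ge \delta$. Let $k$ be the odd number in $\{N+1,N+2\}$. The groups $\pi_i(S^k)$ are finite for all $i>k$~\cite{S}. The number $\Gamma_0 := \Gamma(k+1)$ is finite, by boundedness if $\delta>0$ and by assumption if $\delta=0$. We bound it in terms of $n,N,c$.

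Let $t \ge c$, $p \ge 1$, and let $r \ge \delta$ be a scale. There is a colouring $\chi$ with $t$ colours whose $2^{-p}r$-components have diameter at most $\max\{2^{-p}\Gamma(t),c\}\,r$; if $2^{-p}r<\delta$, we use the given colouring at scale $\delta$. Take maps $F_i \colon V_i \to X$ as in Proposition~\ref{pro:compress}. Give $x$ the colour $(i,\chi(F_i(x)))$, where $i$ is least with $x \in V_i$. A monochromatic $r$-chain is mapped by $F_i$ to a $\chi$-monochromatic $2^{-p}r$-chain. Therefore
\[
\Gamma(mt) \le 1+2\Lambda^p+\max\{2^{-p}\Gamma(t),c\}.
\]
Choosing the least $p \ge 1$ with $(2\Lambda)^p \ge \Gamma(t)$, we get $\Gamma(mt) \le (1+c+3\Lambda)\,\Gamma(t)^\theta$, where $\theta := \log\Lambda/\log(2\Lambda) < 1$. Hence, for $t_j := m^j\max\{k+1,c\}$,
\begin{equation}\label{eq:gain}
\Gamma(t_j) \le C_j\,\Gamma_0^{\,\theta^j}.
\end{equation}
Here and below, $C_j$ and $C_j'$ depend only on $j,n,N,c$.

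Next we apply Lemma~\ref{lem:fewer} repeatedly, always with $M = t_j-1$ and $\Gamma = \Gamma(t_j)$. Let $C$ be its constant and $E := C\,\Gamma(t_j)$. As long as there are at least $k+2$ colours, each application multiplies their number by at most $1-\frac{1}{2(k+2)}$. Thus $\nu_j := \lceil 2(k+2)\log t_j \rceil$ applications reduce $t_j$ colours to at most $k+1$. Starting from a $(t_j,\Gamma(t_j))$-colouring at scale $E^{\nu_j}r$, we arrive at a colouring whose $r$-components have diameter at most $(\nu_j+1)E^{\nu_j+1}r$. With~\eqref{eq:gain}, this gives
\[
\Gamma_0 \le C_j'\,\Gamma_0^{\,(\nu_j+1)\theta^j}.
\]
Since $\nu_j$ grows linearly in $j$, there is a $j = j(n,N,c)$ with $(\nu_j+1)\theta^j \le \frac12$. Then $\Gamma_0 \le (C_j')^2$.

If $k=N+1$, this completes the proof. If $k=N+2$, we apply Lemma~\ref{lem:fewer} once more, with $N+1$ in place of $k$, $M=N+2$, $\Gamma=\Gamma_0$ and $t=N+3$. The condition on homotopy groups is then empty, and $N+2$ colours remain.
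\end{proof}

\begin{thm}\label{thm:main}
For every $n$ there is a constant $\Gamma_n$ such that every metric space of combinatorial dimension at most $n$ has $(n+2,\Gamma_n)$-colourings at all scales, and hence Nagata dimension at most $n+1$. In particular, every injective metric space $X$ satisfies
\[
\dim(X) \le \Ndim(X) \le \dim(X)+1.
\]
\end{thm}

\begin{proof}
It suffices to colour a finite space $S$ of combinatorial dimension at most $n$. Its hull $E(S)$ is compact, injective, and $(n,0)$-hyperbolic by~(I). Being a finite union of convex polytopes of dimension at most $n$, it is $\cH^{n+1}$-null and has Nagata dimension at most $n$, with a constant that may depend on $S$ (see Theorem~2.7 in~\cite{LS}). Now apply Proposition~\ref{pro:main} with $\delta=0$, $N=n$, $c=1$ and $\varphi = \mathrm{id}$.

An injective space $X$ contains a copy of $E(S)$ for every finite $S \subset X$, so its combinatorial dimension is at most $\dim(X)$. The inequality $\dim(X) \le \Ndim(X)$ holds for all metric spaces (Theorem~2.2 in~\cite{LS}).
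\end{proof}

We turn to groups. An isometric action of $G$ on $Y$ is called {\em proper} if $\{g \in G : d(y,gy) \le R\}$ is finite for all $y$ and $R$, and {\em cobounded} if the translates of some ball cover $Y$. If $Y$ is geodesic, a group with such an action is finitely generated and, with any word metric, quasi-isometric to $Y$.

\begin{thm}\label{thm:groups}
Every group $G$ that acts properly and coboundedly by isometries on an injective metric space has finite Nagata dimension. If some subgroup of finite index has a finite classifying complex of dimension $N$, then $\Ndim(G) \le N+1$.
\end{thm}

\begin{proof}
Let $Y$ be the space. Choose $o \in Y$ and $R>0$ such that every $y \in Y$ is within distance $R$ of some point $g(y)o$. By properness, there is a uniform bound on the number of points in a ball of radius $2R$ with mutual distances at least $4R$. So $Y$ contains no copy of $[-2R,2R]^{n+1}$ for large $n$, and by~(II) it is $(n,\delta)$-hyperbolic for some $n$ and some $\delta>0$. Again by properness, $G$ has a finite colouring in which distinct elements $g,g'$ with $d(go,g'o) \le 2R+\delta$ have different colours. If $y$ receives the colour of $g(y)$, then all $\delta$-components in $Y$ have diameter at most $2R$.

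Let $P$ be the nerve of the family of open $2R$-balls about the points $go$, indexed by $G$. It is a countable complex with finitely many orbits of simplices. The normalized functions $\max\{0,2R-d(\cdot\,,go)\}$ define a Lipschitz map $b \colon Y \to P$. By injectivity, $g \mapsto go$ extends to a map $\psi \colon P \to Y$ that is uniformly Lipschitz on simplices. As $Y$ is geodesic, $\varphi := \psi\circ b$ is Lipschitz. It has bounded displacement, and its image is $\cH^{N+1}$-null for $N := \dim P$.

For the second assertion, replace $G$ by the subgroup. It is torsion-free, so it acts freely on $P$. Let $P'$ be the universal cover of its classifying complex, which we may take to be simplicial. Since $P'$ is contractible and $Y$ is injective, there are equivariant maps $P \to P' \to Y$ that are Lipschitz on simplices, constructed skeleton by skeleton on orbit representatives. Taking their composition as $\psi$, we get a map $\varphi$ with the same properties for $N = \dim P'$.

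In either case, every finite set $S \subset Y$ lies in a copy $X \subset Y$ of $E(S)$. Compose $\varphi|_X$ with a $1$-Lipschitz retraction $Y \to X$. Then Proposition~\ref{pro:main} applies to $X$, with data independent of $S$. Hence $Y$ has $(N+2,\Gamma)$-colourings at all scales $r \ge \delta$, for some $\Gamma$. Since $G$ is uniformly discrete and quasi-isometric to $Y$, we get $\Ndim(G) \le N+1$.
\end{proof}

Finally, we return to Lipschitz extensions. By Theorem~1.6 in~\cite{LS}, a Lipschitz map from a closed subset of Nagata dimension at most $k$ of any metric space into a complete, Lipschitz $k$-connected space extends to the whole space, and the loss in the Lipschitz constant depends only on $k$ and the constants in these two hypotheses. Banach spaces and complete CAT(0) spaces are Lipschitz $k$-connected for all $k$, with uniform constants. Theorem~\ref{thm:main} therefore has the following consequence.

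\begin{thm}\label{thm:ext}
For every $n$ there is a constant $L_n$ with the following property. If $Z$ is a subset of combinatorial dimension at most $n$ of a metric space $X$, then every $1$-Lipschitz map from $Z$ into a Banach space or a complete CAT(0) space has an $L_n$-Lipschitz extension to $X$.
\end{thm}

\end{document}
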